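\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\X}{{\mathfrak X}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\textsc{The Hopf invariant one problem for affine quadrics}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We solve the Hopf invariant one problem for smooth affine quadrics over an arbitrary field of characteristic different from $2$. Namely, we determine all pairs of quadratic forms $q$ and $p$ for which the motivic homotopy category contains a map of odd Hopf invariant from $\{q=1\}$ to $\{p=1\}$. They are exactly the pairs for which a composition algebra provides a quadratic Hopf map. The obstructions come from the action of Steenrod operations on Thom classes over \v{C}ech simplicial schemes. Moreover, we show that $\{q=1\}$ is a motivic $H$-space if and only if $q$ is the norm form of a composition algebra.
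\end{abstract}

\section{Introduction}

A theorem of Adams (\cite{A}) says that, for $m \geq 2$, a map $S^{2m-1} \rightarrow S^m$ of odd Hopf invariant exists only if $m$ is $2$, $4$ or $8$. In these dimensions such maps are built from complex numbers, quaternions and octonions. So, continuous maps do not achieve more than the quadratic ones allowed by the theorem of Hurwitz on composition algebras.

The same question makes sense in the motivic homotopy category of Morel and Voevodsky (\cite{MV}). There, split affine quadrics are models of motivic spheres (\cite{ADF}), and the split composition algebras give Hopf maps between them (\cite{DI}). Balderrama, Culver and Quigley studied in \cite{BCQ} the Hopf invariant one problem for the spheres $S^{a,b}$ over any field of characteristic different from $2$. In particular, they determined which of these spheres are represented by smooth schemes with a unital product.

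Over a general field, however, every non-degenerate quadratic form $q$ has its own sphere, the affine quadric $A_q$ of equation $q=1$. The study of these non-split spheres as invertible objects was started by Hu in \cite{Hu}. Their reduced motives are invertible by \cite{B} and determine the form by \cite{BV}, while vector fields on them are investigated in \cite{AL} and \cite{AF}. For these spheres the Hopf invariant one problem asks for a list of quadratic forms. Passing to the algebraic closure restricts only their dimensions. Over the real numbers one can also use spheres with involution, whose Hopf structures are studied in \cite{Ir}. To our knowledge, the problem has not been answered over a general field.

In this work we give the complete list. Let $\pi$ be the norm form of a composition algebra of dimension $m \in \{2,4,8\}$, let $a$ and $c$ be non-zero scalars, and set
$$q=a\pi \perp ac\pi, \qquad p=\la 1 \ra \perp c\pi.$$
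Then, the usual formula for the Hopf map (see \cite{O}) defines a quadratic morphism $A_q \rightarrow A_p$ of Hopf invariant one. We will prove that \textit{no other pair of forms of dimensions $2m$ and $m+1$, with $m \geq 2$, admits a map of odd Hopf invariant}, not even in the motivic homotopy category. We will also obtain a homotopic version of the theorem of Hurwitz: \textit{$A_q$ is an $H$-space if and only if $q$ is a Pfister form of dimension at most $8$}.

The proof uses the Thom class of $A_q$ over a \v{C}ech simplicial scheme which splits $q$. This technique is due to Smirnov and Vishik (\cite{SV}), and we take the Thom isomorphism in the form given by Tanania in \cite{T}. The coefficients of the Steenrod squares on the Thom class are a version of the \textit{subtle Stiefel-Whitney classes} of \cite{SV}. On the cone of a map of Hopf invariant one, Adem relations force the first coefficients of the target to vanish, and this determines the shape of $p$. The Cartan formula then expresses the coefficients of the source in terms of those of the target, so we can compare $q$ with the source of a quadratic Hopf map. For $m=8$ this step involves invariants of degree $3$ and $4$, which ordinary Stiefel-Whitney classes do not detect in general. We detect them by Voevodsky's theorem on Margolis homology.

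The text is arranged as follows. Section $2$ fixes the notation and lists the facts on quadratic forms and Steenrod operations that we need. Thom classes are introduced in section $3$, and in section $4$ we compute the action of a Milnor operation on those attached to Pfister forms. Section $5$ deals with the Hopf invariant and with the constraints it imposes on Thom classes. The main theorem is proven in section $6$. Finally, section $7$ contains the application to multiplications on affine quadrics.

\section{Notation}

All fields have characteristic different from $2$ and all quadratic forms are non-degenerate. We write $\HH$ for the hyperbolic plane. A form is called \textit{split} if it is isometric to $d\HH$ or to $\la 1 \ra \perp d\HH$. The pure part $\varphi'$ of a Pfister form $\varphi$ is defined by $\varphi \cong \la 1 \ra \perp \varphi'$. Recall that the norm forms of composition algebras are the Pfister forms of dimension at most $8$. We will use the following results, all of which can be found in \cite{EKM}.

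\begin{enumerate}
\item[(Q1)] An isotropic Pfister form is hyperbolic, and $\lambda\varphi \cong \varphi$ for any non-zero value $\lambda$ of a Pfister form $\varphi$. If $\varphi$ is anisotropic, then an anisotropic form which becomes hyperbolic over the function field $k(\varphi)$ is divisible by $\varphi$.
\item[(Q2)] (Knebusch) If $r$ is a non-hyperbolic form of even dimension, then over some field extension $r$ becomes isometric to $\lambda\varphi \perp l\HH$, where $\varphi$ is an anisotropic $j$-fold Pfister form and $j \geq 1$. If $r$ has dimension $2^n$ and is not similar to a Pfister form, then one can take $j<n$.
\item[(Q3)] (Hoffmann, \cite{H}) If $r$ is anisotropic and $\dim r \leq 2^n < \dim r'$ for some $n$, then $r$ stays anisotropic over $k(r')$.
\end{enumerate}

We denote by ${\mathcal H}(k)$ and ${\mathcal H}_{\bullet}(k)$ the unpointed and the pointed $\mathbb{A}^1$-homotopy categories. Motivic cohomology is taken with $\Z/2$-coefficients, and a class in $H^{a,w}$ is said to have bidegree $(w)[a]$ and weight $w$. The cohomology of the base field is $H=K^M(k)/2[\tau]$, and $\rho$ is the class of $-1$. A motivic space has no cohomology in negative weights, and a smooth scheme has none in bidegrees $(w)[a]$ with $a>2w$. Purely inseparable extensions affect neither this cohomology nor the anisotropy of forms, so any field can be replaced by its perfect closure whenever a reference requires it.

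The Steenrod square $Sq^i$ has bidegree $([i/2])[i]$ and the Milnor operation $Q_i$ has bidegree $(2^i-1)[2^{i+1}-1]$. They commute with both suspensions. The properties below are proven in \cite{V1} (see \cite[Theorem 5.1]{HKO} for the Adem relations).

\begin{enumerate}
\item[(S1)] $Sq^1$ is a derivation, $Sq^1\tau=\rho$, $Sq^{2i+1}=Sq^1Sq^{2i}$ and
$$Sq^{2i}(uv)=\sum_{l=0}^{i}Sq^{2l}u \cdot Sq^{2i-2l}v+\tau\sum_{l=0}^{i-1}Sq^{2l+1}u \cdot Sq^{2i-2l-1}v.$$
\item[(S2)] If $m$ is even and $x$ has bidegree $(m/2)[m]$, then $Sq^mx=x^2$ and $Sq^ix=0$ for $i>m$.
\item[(S3)] $Sq^4Sq^6=Sq^{10}+Sq^8Sq^2$ and, for $m$ divisible by $4$,
$$Sq^2Sq^{m-1}=Sq^{m+1}+Sq^mSq^1+\rho Sq^{m-1}Sq^1.$$
\item[(S4)] $Q_{j-1}$ is a left $H$-linear combination of non-empty products of operations $Sq^i$ with $0<i<2^j$.
\end{enumerate}

\section{Thom classes over a \v{C}ech simplicial scheme}

For a quadratic form $q$ over $k$, let $T_q$ be the homotopy cofiber of $(A_q)_+ \rightarrow Spec(k)_+$. We begin with the well known effect of adding a hyperbolic plane (compare \cite[Lemma 34]{B}).

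\begin{prop}\label{susp}
There is an equivalence $T_{q \perp \HH} \simeq \mathbb{P}^1 \wedge T_q$. In particular, $T_q \simeq S^{N,[N/2]}$ if $q$ is split of dimension $N$.
\end{prop}
\begin{proof}
Write $A_{q \perp \HH}$ as $q(v)+xy=1$. Then, $T_{q \perp \HH}$ is the cofiber of the map $x:(A_{q \perp \HH})_+ \rightarrow \mathbb{A}^1_+$. Over $\Gm$ this map is a trivial vector bundle. Its fiber over $0$ is the smooth divisor $A_q \times \mathbb{A}^1$, whose normal bundle is trivialised by $x$. By homotopy purity, $T_{q \perp \HH}$ is the cofiber of $\mathbb{P}^1 \wedge (A_q \times \mathbb{A}^1)_+ \rightarrow \mathbb{P}^1$, which is $\mathbb{P}^1 \wedge T_q$. The second claim follows since $T_0=S^0$ and $T_{\la 1 \ra} \simeq S^1$.
\end{proof}

Let $Y$ be a non-empty smooth scheme over $k$. Its \v{C}ech simplicial scheme $\X$ has components $Y^{n+1}$. It is simplicially equivalent to the subsheaf of the point whose stalk at a henselian local ring is non-empty exactly when $Y$ has a point over the residue field. Hence, $\X$ depends only on the class of fields over which $Y$ has a point. Moreover, an inclusion between two such classes gives a unique map between the corresponding \v{C}ech simplicial schemes. We have $H^{0,0}(\X)=\Z/2$.

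We say that $\X$ \textit{splits} $q$ if $q$ is split over every field over which $Y$ has a point. In this case we can multiply $Y$ by the variety of isometries between $q$ and the split form without changing $\X$. So, we may assume that $q$ is isometric to the split form over $Y$.

\begin{prop}\label{thom}
Suppose that $\X$ splits the $N$-dimensional form $q$. Then, $\tH(\X_+ \wedge T_q)$ is a free $H(\X)$-module on a unique class $U_q$ of bidegree $([N/2])[N]$.
\end{prop}
\begin{proof}
The projection $\X \times A_q \rightarrow \X$ is smooth, and over each simplicial component it is a product with the split affine quadric. By Proposition \ref{susp} the reduced motive of this quadric is a Tate motive. For such a morphism, \cite[Proposition 3.3]{T} (see also \cite[Proposition 3.1.5]{SV}) says that, with $\Z/2$-coefficients, the cone is isomorphic in the category of motives over the base to the reduced motive of the fiber shifted by $[1]$. This gives the generator. It is unique since $H^{0,0}(\X)=\Z/2$.
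\end{proof}

By uniqueness, the \textit{Thom class} $U_q$ is compatible with field extensions and with maps of \v{C}ech simplicial schemes. For the same reason, $U_{q \perp \HH}$ is the suspension of $U_q$. We define classes $s_i(q) \in H^{i,[i/2]}(\X)$ by
$$Sq^iU_q=s_i(q)U_q.$$
It follows that $s_i(q \perp \HH)=s_i(q)$, and that $s_i(q)=0$ for $i>0$ when $q$ is split.

The image $e$ of $U_q$ in $H(\X)$ will be called the \textit{Euler class}. By the long exact sequence of the cofiber, it generates the kernel of $H(\X) \rightarrow H(\X \times A_q)$.

We will need one family of quadrics. Suppose that $q$ has even dimension and let $t$ be the coordinate of $\Gm$. If $q$ is hyperbolic over $Y$, then $tq$ is hyperbolic over $Y \times \Gm$. So, the proof of Proposition \ref{thom} provides a Thom class and an Euler class for $\{tq=1\}$ over $\X \times \Gm$. At $t=\lambda$ they restrict to those of $\lambda q$.

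\section{\v{C}ech simplicial scheme and Thom classes of a Pfister form}

We first collect the results of Voevodsky needed in this section. Denote by $\widetilde{\X}$ the cofiber of $\X_+ \rightarrow Spec(k)_+$. For a $j$-fold Pfister form $\varphi$ with $j \geq 1$, denote by $\X_{\varphi}$ the \v{C}ech simplicial scheme of its projective quadric.

\begin{enumerate}
\item[(V1)] For any \v{C}ech simplicial scheme, $\tH^{a,w}(\widetilde{\X})=0$ for $a \leq w+1$, and $H^{a,w}(\X) \cong \tH^{a+1,w}(\widetilde{\X})$ for $a>w$. Moreover, $H^{w+1,w}(\X)$ is naturally identified with the subgroup of $H^{w+1}_{et}(k,\Z/2)$ of classes vanishing at the generic points of $Y$. These are consequences of the Beilinson-Lichtenbaum conjecture at the prime $2$ (\cite{V2}, see also \cite{OVV}).
\item[(V2)] For $0 \leq i \leq j-1$, the kernel and the image of $Q_i$ on $\tH(\widetilde{\X}_{\varphi})$ coincide (\cite[section 3]{V2}).
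\item[(V3)] Let $d=2^{j-1}$. There is a distinguished triangle
$$M(\X_{\varphi})(d-1)[2d-2] \rightarrow M_{\varphi} \rightarrow M(\X_{\varphi}) \rightarrow M(\X_{\varphi})(d-1)[2d-1]$$
where the Rost motive $M_{\varphi}$ is a direct summand of the motive of a smooth projective quadric (\cite[Theorem 4.4]{V2}).
\end{enumerate}

For the rest of this section, $\varphi$ is an anisotropic $j$-fold Pfister form with $j \geq 1$, and $d=2^{j-1}$. The symbol of $\varphi$ is a non-zero element of $H^j_{et}(k,\Z/2)$. By (V1) it corresponds to a class $\gamma_{\varphi} \in H^{j,j-1}(\X_{\varphi})$. We set
$$\mu_{\varphi}=Q_{j-2} \cdots Q_0(\gamma_{\varphi}) \in H^{2d-1,d-1}(\X_{\varphi})$$
which means $\mu_{\varphi}=\gamma_{\varphi}$ for $j=1$. The next lemma is proven by the argument used in \cite{V2} and \cite{OVV}.

\begin{lem}\label{mu}
The following statements hold:\\
1) $Q_{j-1}\mu_{\varphi} \neq 0$;\\
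2) if $\theta$ is an $h$-fold Pfister form with $h \geq \max(1,j-1)$ such that $\X_{\theta}$ splits $\varphi$, then $\mu_{\varphi}$ has non-zero image in $H(\X_{\theta})$;\\
3) $H^{2d-1,d-1}(\X_{\varphi})=\Z/2 \cdot \mu_{\varphi}$ and $H^{2d-2,d-2}(\X_{\varphi})=0$.
\end{lem}
\begin{proof}
Let $\theta$ be as in 2). By (V1), $\gamma_{\varphi}$ gives a non-zero class $\gamma_0 \in \tH^{j+1,j-1}(\widetilde{\X}_{\theta})$. The class $\gamma_i=Q_{i-1} \cdots Q_0(\gamma_0)$ has bidegree
$$(j-2+2^i-i)[j-1+2^{i+1}-i].$$
Suppose that $i \leq h-1$ and $Q_i\gamma_i=0$. By (V2), $\gamma_i=Q_iz$ for a class $z$ of bidegree $(j-1-i)[j-i]$, and $z=0$ by (V1). By induction we get that $\gamma_i \neq 0$ for all $i \leq h$. Taking $i=j-1$ we obtain 2). Taking $\theta=\varphi$ and $i=j$ we obtain 1).

For $a>2w$ we have $H^{a,w}(M_{\varphi})=0$. So, by (V3), $H^{a,w}(\X_{\varphi})$ is a quotient of $H^{a-2d+1,w-d+1}(\X_{\varphi})$. For the two groups in 3), the latter is respectively $H^{0,0}(\X_{\varphi})=\Z/2$ and a group of weight $-1$. Since $\mu_{\varphi} \neq 0$, this proves 3).
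\end{proof}

We can now compute the action of $Q_{j-1}$ on the Thom classes attached to $\varphi$. The result parallels the computation of the subtle Stiefel-Whitney classes of Pfister forms in \cite{SV}. We give a direct proof, which covers all scalar multiples and does not require $-1$ to be a square.

\begin{prop}\label{milnor}
Let $r$ be either $-\varphi' \perp l\HH$ or $\lambda\varphi \perp l\HH$, where $\lambda \in k^{\times}$ and $l \geq 0$. Then, $\X_{\varphi}$ splits $r$ and
$$Q_{j-1}U_r=\mu_{\varphi}U_r.$$
\end{prop}
\begin{proof}
The first claim is clear. By Proposition \ref{susp} we may assume that $l=0$. We treat the two forms separately.

1) \textit{$r=-\varphi'$}: the form $\varphi$ is isotropic over any field over which $A_r$ has a point, so $\X_{\varphi} \times A_r \simeq A_r$. The class $\mu_{\varphi}$ vanishes on the smooth scheme $A_r$ because of its bidegree. Hence, the Euler class $e \in H^{2d-1,d-1}(\X_{\varphi})$ is not zero, and $e=\mu_{\varphi}$ by 3) of Lemma \ref{mu}. Write $Q_{j-1}U_r=sU_r$ with $s \in H^{2d-1,d-1}(\X_{\varphi})$. Then, $se=Q_{j-1}e \neq 0$ by 1) of Lemma \ref{mu}. Therefore $s \neq 0$, that is $s=\mu_{\varphi}$.

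2) \textit{$r=\lambda\varphi$}: let $U$ and $e$ be the Thom class and the Euler class of the family $\{t\varphi=1\}$ over $\X_{\varphi} \times \Gm$. We have
$$H(\X_{\varphi} \times \Gm)=H(\X_{\varphi}) \oplus \{t\} \cdot H(\X_{\varphi}).$$
The fiber over $t=1$ has a rational point, so its Euler class vanishes. Thus, $e=\{t\}e_1$ for some $e_1 \in H^{2d-1,d-1}(\X_{\varphi})$.

We claim that $e \neq 0$. It suffices to check this over the field $k(t)$. There, $\psi=\varphi \otimes \la 1,-t \ra$ is an anisotropic $(j+1)$-fold Pfister form split by $\X_{\varphi}$. By 2) of Lemma \ref{mu}, applied to $\psi$, the class $\mu_{\psi}$ has non-zero image in $H(\X_{\varphi})$. On the other hand, $\psi$ is isotropic over any field over which $A_{t\varphi}$ has a point. So, the map $\X_{\varphi} \times A_{t\varphi} \rightarrow \X_{\psi}$ factors through the smooth scheme $A_{t\varphi}$, on which $\mu_{\psi}$ vanishes. It follows that $H(\X_{\varphi}) \rightarrow H(\X_{\varphi} \times A_{t\varphi})$ is not injective, which proves the claim.

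As a consequence, $e=\{t\}\mu_{\varphi}$ and $Q_{j-1}e=\{t\}Q_{j-1}\mu_{\varphi} \neq 0$. Write $Q_{j-1}U=sU$. As in the first case, $s$ is a non-zero element of
$$H^{2d-1,d-1}(\X_{\varphi} \times \Gm)=H^{2d-1,d-1}(\X_{\varphi}) \oplus \{t\} \cdot H^{2d-2,d-2}(\X_{\varphi}).$$
By 3) of Lemma \ref{mu} we get $s=\mu_{\varphi}$. Restricting to $t=\lambda$ gives the result.
\end{proof}

We will use the previous proposition through the following two non-vanishing statements.

\begin{cor}\label{nonzero}
Let $r$ be as in Proposition \ref{milnor}. Then:\\
1) if $j \leq 2$ and $\X$ splits $\varphi$, we have $s_i(r) \neq 0$ in $H(\X)$ for some $1 \leq i \leq j$;\\
2) if $\theta$ is as in 2) of Lemma \ref{mu}, we have $s_i(r) \neq 0$ in $H(\X_{\theta})$ for some $0<i<2^j$.
\end{cor}
\begin{proof}
By Proposition \ref{milnor} and Lemma \ref{mu}, $Q_{j-1}U_r$ is not zero over $\X_{\theta}$. So, 2) follows from (S4). For $j \leq 2$, since $Sq^3=Sq^1Sq^2$, the case $\theta=\varphi$ shows that $s_i(r) \neq 0$ in $H(\X_{\varphi})$ for some $1 \leq i \leq j$. This class has bidegree $(0)[1]$ or $(1)[2]$. In these bidegrees the map $H(\X_{\varphi}) \rightarrow H(\X)$ is injective by (V1).
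\end{proof}

\section{The cone of a map of Hopf invariant one}

Let $q$ and $p$ be forms of dimensions $2m$ and $m+1$ with $m \geq 2$, and let $f:A_q \rightarrow A_p$ be a morphism in ${\mathcal H}(k)$. Denote by $C_f$ the cofiber of $f_+$. The composition $(A_q)_+ \rightarrow (A_p)_+ \rightarrow Spec(k)_+$ gives a cofiber sequence
$$C_f \rightarrow T_q \rightarrow T_p.$$
Suppose that $\X$ splits $q$ and $p$. The weight of $U_p$ is smaller than that of $U_q$, so $U_p$ pulls back to zero on $\X_+ \wedge T_q$. We obtain a short exact sequence of $H(\X)$-modules, compatible with Steenrod operations,
\begin{equation}\label{ses}
0 \rightarrow H(\X) \cdot U_q \rightarrow \tH(\X_+ \wedge C_f) \xrightarrow{\delta} H(\X) \cdot U_p \rightarrow 0 \tag{$*$}
\end{equation}
where $\delta$ has bidegree $(0)[1]$. Let $y$ be the image of $U_q$. For weight reasons there is a unique class $x$ of bidegree $([(m+1)/2])[m]$ with $\delta x=U_p$. The classes $x$ and $y$ form a basis.

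Over an algebraic closure $\bar{k}$ we can take $\X$ to be the point. We say that $f$ has \textit{Hopf invariant one} if $x^2 \neq 0$ over $\bar{k}$. This is the usual Hopf invariant taken modulo $2$, and it is preserved by field extensions. For $k \subset \mathbb{C}$ the condition means that the induced map $S^{2m-1} \rightarrow S^m$ has odd Hopf invariant.

Over $\bar{k}$ the two quadrics are motivic spheres by \cite{ADF}. Their \'etale realisations (\cite{Is}) are $2$-adic spheres, and the motivic cohomology of $C_f$, being free over $\Z/2[\tau]$, injects into \'etale cohomology. Hence, by the theorem of Adams, \textit{Hopf invariant one can occur only for $m \in \{2,4,8\}$} (see also \cite[section 6]{BCQ}). From now on $m=2^n$ with $1 \leq n \leq 3$.

Let us first check that the classical formula has the expected property over any field.

\begin{prop}\label{classical}
Let $\pi$ be the norm form of an $m$-dimensional composition algebra and $a,c \in k^{\times}$. Set $q=a\pi \perp ac\pi$ and $p=\la 1 \ra \perp c\pi$. Then,
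$$f(v,w)=\big(a\pi(v)-ac\pi(w),\ 2a\,vw\big)$$
defines a morphism of schemes $A_q \rightarrow A_p$ of Hopf invariant one.
\end{prop}
\begin{proof}
Since $\pi$ is multiplicative, $p(f(v,w))=q(v,w)^2$, so $f$ is well defined. Over $\bar{k}$ we can rescale the variables and assume $a=c=1$. Denote by $(z,u)$ the coordinates on $A_p$. Over the open subset $\{z \neq -1\}$, a point in the fiber of $f$ is the same as a vector $v$ with $\pi(v)=(1+z)/2$, because $w$ is recovered from $2vw=u$. Since $\pi$ is hyperbolic and $1+z$ is invertible, $f$ is a product with $A_{\pi}$ over this subset. Exchanging the roles of $v$ and $w$, the same holds over $\{z \neq 1\}$.

The Thom classes of $\pi$ over these two open subsets agree on the intersection, since we are working with $\Z/2$-coefficients. By the Mayer-Vietoris sequence, $\tH(C_f)$ is then a free $H(A_p)$-module on a class of bidegree $(m/2)[m]$, which must be $x$. The restriction $x_0$ of $x$ to $A_p$ has boundary $U_p$, so it is not zero. Therefore, $x^2=x_0 \cdot x \neq 0$.
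\end{proof}

We now go back to a general $f$ of Hopf invariant one and to a general $\X$ splitting $q$ and $p$. By (S2) we have $\delta(x^2)=Sq^mU_p=s_m(p)U_p$. The coefficient of $y$ in $x^2$ lies in $H^{0,0}(\X)=\Z/2$ and can be computed over $\bar{k}$. Hence,
\begin{equation}\label{square}
x^2=y+s_m(p)x. \tag{$**$}
\end{equation}
In particular, $x$ and $x^2$ form a basis of $\tH(\X_+ \wedge C_f)$. This has two consequences. The first one concerns the target, and we state it in a form which will also apply to $H$-spaces.

\begin{lem}\label{adem}
Let $Z$ be a pointed motivic space. Suppose that $\tH(\X_+ \wedge Z)$ is a free $H(\X)$-module on $x$ and $x^2$, where $x$ has bidegree $(m/2)[m]$. Then, $Sq^ix=0$ for $1 \leq i<n$.
\end{lem}
\begin{proof}
There is nothing to prove for $m=2$, so let $m$ be $4$ or $8$. Denote by $L$ the submodule $H(\X) \cdot x$. For $i<m$ the weight of $Sq^ix$ is smaller than that of $x^2$, so $Sq^ix=s_ix$ for some $s_i \in H(\X)$. By (S1) and (S2), it follows that $L$ is stable under $Sq^i$ for $i<m$, and that
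$$Sq^m(bx) \equiv bx^2 \pmod{L}$$
for any $b \in H(\X)$.

Apply to $x$ the second relation of (S3). The terms $Sq^2Sq^{m-1}x$ and $\rho Sq^{m-1}Sq^1x$ lie in $L$, while $Sq^{m+1}x=0$. Hence, $Sq^m(s_1x)$ lies in $L$, which means that $s_1=0$.

For $m=8$, apply to $x$ also the first relation of (S3). We have $Sq^4Sq^6x \in L$ and $Sq^{10}x=0$. Hence, $Sq^8(s_2x)$ lies in $L$, and $s_2=0$.
\end{proof}

The second consequence is that the target determines the classes of the source.

\begin{lem}\label{cartan}
Let $A_{q_0} \rightarrow A_p$ and $A_{q_1} \rightarrow A_p$ be two morphisms of Hopf invariant one, and suppose that $\X$ splits $q_0$, $q_1$ and $p$. Then, $s_i(q_0)=s_i(q_1)$ in $H(\X)$ for all $i<2m$.
\end{lem}
\begin{proof}
Let $f:A_q \rightarrow A_p$ be any of the two maps. By \eqref{ses}, by (S2) and by looking at weights, we have
$$Sq^ix=
\begin{cases}
s_i(p)x, & i<m \\
x^2, & i=m \\
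0, & i>m.
\end{cases}$$
In the Cartan formula for a square, the terms off the diagonal cancel in pairs. Let $i<m$ and let $\epsilon \in \{0,1\}$ be the parity of $i$. Then,
$$Sq^{2i}(x^2)=\tau^{\epsilon}s_i(p)^2x^2, \qquad Sq^{2i+1}(x^2)=\epsilon\rho\, s_i(p)^2x^2.$$
By \eqref{square} we have $y=x^2+s_m(p)x$. So, for $i<2m$, the formulas above together with (S1) express $Sq^iy$ in the basis $x,x^2$ with coefficients that depend only on $p$ and $\X$. On the other hand, $Sq^iy=s_i(q)y$ by \eqref{ses}, so the coefficient of $x^2$ in $Sq^iy$ is $s_i(q)$. This class is then the same for $q=q_0$ and $q=q_1$.
\end{proof}

\section{Maps of Hopf invariant one between affine quadrics}

In this section we prove the main result. We start by determining the possible targets.

\begin{prop}\label{target}
If there is a morphism $f:A_q \rightarrow A_p$ of Hopf invariant one, then $p \cong \la 1 \ra \perp c\pi$ for some $c \in k^{\times}$ and some $n$-fold Pfister form $\pi$.
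\end{prop}
\begin{proof}
Let $K$ be the function field of $A_q$, which is also that of the projective quadric of $q \perp \la -1 \ra$. The generic point of $A_q$ composed with $f$ gives a morphism $Spec(K) \rightarrow A_p$ in ${\mathcal H}(K)$. Any such morphism comes from a rational point by \cite[section 2, Corollary 3.22]{MV}. Hence, $p \perp \la -1 \ra$ is isotropic over $K$. Since
$$\dim(p \perp \la -1 \ra)=m+2 \leq 2^{n+1}<\dim(q \perp \la -1 \ra),$$
it is isotropic over $k$ by (Q3). So, $p \cong \la 1 \ra \perp r$ for a form $r$ of dimension $2^n$.

Suppose that $r$ is not similar to a Pfister form. In particular, it is not hyperbolic. By (Q2), after a field extension we have $r \cong \lambda\varphi \perp l\HH$, where $\varphi$ is an anisotropic $j$-fold Pfister form with $1 \leq j<n$. We extend scalars further to the function field of $\varphi \perp \la \lambda \ra$. By (Q3) the form $\varphi$ stays anisotropic, and it now represents $-\lambda$. So, $\lambda\varphi \cong -\varphi$ by (Q1), and
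$$p \cong -\varphi' \perp (l+1)\HH.$$
Choose any $\X$ which splits both $\varphi$ and $q$. Lemma \ref{adem} applied to $C_f$ gives, by \eqref{ses}, that $s_i(p)=0$ in $H(\X)$ for $1 \leq i \leq j$. Since $j \leq 2$, this contradicts 1) of Corollary \ref{nonzero}.
\end{proof}

It remains to identify the source. We do so by comparing $f$ with a quadratic Hopf map having the same target.

\begin{thm}\label{main}
Let $k$ be a field of characteristic different from $2$, and let $q$ and $p$ be quadratic forms over $k$ of dimensions $2m$ and $m+1$, where $m \geq 2$ is any integer. The following conditions are equivalent:\\
1) there is a morphism $A_q \rightarrow A_p$ of Hopf invariant one in ${\mathcal H}(k)$;\\
2) there is a morphism of schemes $A_q \rightarrow A_p$ of Hopf invariant one given by homogeneous quadratic polynomials;\\
3) $m \in \{2,4,8\}$ and there are an $m$-dimensional Pfister form $\pi$ and scalars $a,c \in k^{\times}$ such that
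$$q \cong a\pi \perp ac\pi, \qquad p \cong \la 1 \ra \perp c\pi.$$
\end{thm}
\begin{proof}
By Proposition \ref{classical}, 3) implies 2), which obviously implies 1).

Assume 1). We have seen that $m=2^n$ with $1 \leq n \leq 3$. By Proposition \ref{target}, $p \cong \la 1 \ra \perp c\pi$ for an $n$-fold Pfister form $\pi$. Consider the $(n+1)$-fold Pfister form $\sigma=\pi \perp c\pi$. By Proposition \ref{classical}, both $A_q$ and $A_{\sigma}$ admit a map of Hopf invariant one to $A_p$.

We claim that, over any field extension of $k$, the form $q$ is hyperbolic if and only if $\sigma$ is. Suppose on the contrary that over some field $K$ one of them, say $q_0$, is hyperbolic, while the other one, say $q_1$, is not. By (Q2), after enlarging $K$ we have
$$q_1 \cong \lambda\varphi \perp l\HH$$
where $\varphi$ is an anisotropic $j$-fold Pfister form with $1 \leq j \leq n+1$. We now choose a Pfister form $\theta$ according to two cases.

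1) \textit{$\pi_K$ is hyperbolic, or $\varphi$ stays anisotropic over $K(\pi)$}: replacing $K$ by $K(\pi)$ if necessary, we may assume that $\pi$ is hyperbolic and $\varphi$ is anisotropic. Then, $p$ is split, and we set $\theta=\varphi$.

2) \textit{$\pi_K$ is anisotropic and $\varphi$ becomes isotropic over $K(\pi)$}: by (Q1), $\varphi$ is divisible by $\pi$, and we set $\theta=\pi$. Notice that $n \geq j-1$.

In both cases $\X_{\theta}$ splits $q_0$, $q_1$ and $p$, and $\theta$ satisfies the hypothesis of 2) of Lemma \ref{mu}. Since $q_0$ is hyperbolic, Lemma \ref{cartan} gives
$$s_i(q_1)=s_i(q_0)=0$$
in $H(\X_{\theta})$ for all $0<i<2m$. As $2^j \leq 2m$, this contradicts 2) of Corollary \ref{nonzero}. The claim is proven.

If $\sigma$ is hyperbolic over $k$, then so is $q$, and $q \cong \sigma$. If $\sigma$ is anisotropic, then the anisotropic part of $q$ is non-zero and becomes hyperbolic over $k(\sigma)$. By (Q1) it is divisible by $\sigma$. Since $\dim q=\dim \sigma$, we conclude that $q \cong a\sigma$ for some $a \in k^{\times}$, which is 3).
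\end{proof}

The theorem takes a simple form when one of the two quadrics is a split motivic sphere.

\begin{cor}\label{splitcase}
Let $m \in \{2,4,8\}$ and let $q$ and $p$ have dimensions $2m$ and $m+1$. Then:\\
1) if $p$ is split, a map $A_q \rightarrow A_p$ of Hopf invariant one exists if and only if $q$ is hyperbolic;\\
2) if $q$ is hyperbolic, such a map exists if and only if $p \cong \la 1 \ra \perp -\pi$ for a Pfister form $\pi$.
\end{cor}
\begin{proof}
In the notation of Theorem \ref{main}, $p$ is split exactly when $\pi$ is hyperbolic, and $q$ is hyperbolic exactly when $c\pi \cong -\pi$.
\end{proof}

For example, suppose that $-1$ is a square in $k$ and that $q$ is an anisotropic $4$-fold Pfister form. All the ordinary Stiefel-Whitney classes of $q$ of positive degree vanish. Nevertheless, $A_q$ has no map of Hopf invariant one to the split sphere $S^{8,4}$.

\section{Applications to multiplications on affine quadrics}

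In topology, the solution of the Hopf invariant one problem tells which spheres are $H$-spaces. We finish by answering the same question for affine quadrics. By an \textit{$H$-space} we mean a pointed motivic space $A$ with a morphism $A \times A \rightarrow A$ in ${\mathcal H}_{\bullet}(k)$ which restricts to the identity on both factors. For split forms the following result is contained in \cite[Theorem 6.4.5]{BCQ}.

\begin{thm}\label{hspace}
For a quadratic form $r$ of positive dimension over $k$ the following conditions are equivalent:\\
1) $r$ is the norm form of a composition algebra;\\
2) $A_r$ has a rational point $v_0$ such that the orbit map $O(r) \rightarrow A_r$, $g \mapsto gv_0$, has a section;\\
3) there is a morphism of schemes $A_r \times A_r \rightarrow A_r$ with a two-sided unit;\\
4) $A_r$, pointed by some rational point, is an $H$-space.
\end{thm}
\begin{proof}
If 1) holds, we take as $v_0$ the unit of the algebra, and left multiplication provides a section. If $g$ is a section as in 2), then $(v,w) \mapsto g(v)g(v_0)^{-1}w$ is a product with unit $v_0$. Clearly, 3) implies 4).

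Assume 4) and let $m=\dim r$. The form $r$ represents $1$, so it is a Pfister form if $m \leq 2$. Suppose that $m \geq 3$. Since $A_r$ is pointed, $T_r$ is its simplicial suspension. The cone $Z$ of the Hopf construction $\Sigma(A_r \wedge A_r) \rightarrow \Sigma A_r$ then fits in a cofiber sequence
$$T_r \rightarrow Z \rightarrow T_r \wedge T_r.$$
Over $\bar{k}$ the quadric $A_r$ is a motivic sphere, and the Hopf construction of its product has Hopf invariant one (\cite[Lemma 6.4.3]{BCQ}). As in section $5$, it follows that $m=2^n$ with $n$ equal to $2$ or $3$.

Suppose that $r$ is not similar to a Pfister form. By (Q2), after a field extension we have $r \cong \lambda\varphi \perp l\HH$, where $\varphi$ is an anisotropic $j$-fold Pfister form with $1 \leq j<n$. Over $\X_{\varphi}$ the reduced motive of $T_r$ is a Tate motive, by the proof of Proposition \ref{thom}. Hence, $\tH((\X_{\varphi})_+ \wedge T_r \wedge T_r)$ is free on a class of bidegree $(m)[2m]$, and the boundary of $U_r$ in the long exact sequence vanishes for weight reasons. So, $\tH((\X_{\varphi})_+ \wedge Z)$ is free on a class $x$ which restricts to $U_r$ and on a class $y$ of bidegree $(m)[2m]$.

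The coefficient of $y$ in $x^2$ can be computed over an algebraic closure, where it is $1$. Thus, Lemma \ref{adem} applies to $Z$ and gives $s_i(r)=0$ for $1 \leq i \leq j$. This contradicts 1) of Corollary \ref{nonzero}.

Therefore, $r$ is similar to a Pfister form. Since it represents $1$, it is a Pfister form by (Q1), and its dimension is at most $8$.
\end{proof}

Condition 2) says that the tangent bundle of $A_r$ is constant as a quadratic bundle. It is much more restrictive than the triviality of the underlying vector bundle, which holds for many other forms by \cite{AF}.

\footnotesize{
\begin{thebibliography}{99}

\bibitem{A} J. F. Adams, \textit{On the non-existence of elements of Hopf invariant one}, Ann. of Math. 72 (1960).

\bibitem{AF} A. Ananyevskiy, J. Fasel, \textit{The vector fields problem on smooth affine quadrics}, arXiv:2611.35285.

\bibitem{AL} A. Ananyevskiy, M. Levine, \textit{Combing a hedgehog over a field}, Algebra Number Theory 19 (2025).

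\bibitem{ADF} A. Asok, B. Doran, J. Fasel, \textit{Smooth models of motivic spheres and the clutching construction}, Int. Math. Res. Not. IMRN (2017).

\bibitem{B} T. Bachmann, \textit{On the invertibility of motives of affine quadrics}, Doc. Math. 22 (2017).

\bibitem{BV} T. Bachmann, A. Vishik, \textit{Motivic equivalence of affine quadrics}, Math. Ann. 371 (2018).

\bibitem{BCQ} W. Balderrama, D. L. Culver, J. D. Quigley, \textit{The motivic lambda algebra and motivic Hopf invariant one problem}, arXiv:2112.07479.

\bibitem{DI} D. Dugger, D. C. Isaksen, \textit{Motivic Hopf elements and relations}, New York J. Math. 19 (2013).

\bibitem{EKM} R. Elman, N. Karpenko, A. Merkurjev, \textit{The algebraic and geometric theory of quadratic forms}, Amer. Math. Soc. Colloq. Publ. 56 (2008).

\bibitem{H} D. W. Hoffmann, \textit{Isotropy of quadratic forms over the function field of a quadric}, Math. Z. 220 (1995).

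\bibitem{HKO} M. Hoyois, S. Kelly, P. A. {\O}stv{\ae}r, \textit{The motivic Steenrod algebra in positive characteristic}, J. Eur. Math. Soc. 19 (2017).

\bibitem{Hu} P. Hu, \textit{On the Picard group of the stable $\mathbb{A}^1$-homotopy category}, Topology 44 (2005).

\bibitem{Ir} K. Iriye, \textit{Hopf $\tau$-spaces and $\tau$-homotopy groups}, J. Math. Kyoto Univ. 22 (1983).

\bibitem{Is} D. C. Isaksen, \textit{Etale realization on the $\mathbb{A}^1$-homotopy theory of schemes}, Adv. Math. 184 (2004).

\bibitem{MV} F. Morel, V. Voevodsky, \textit{$\mathbb{A}^1$-homotopy theory of schemes}, Publ. Math. Inst. Hautes \'Etudes Sci. 90 (1999).

\bibitem{O} T. Ono, \textit{Variations on a theme of Euler: quadratic forms, elliptic curves, and Hopf maps}, Plenum Press (1994).

\bibitem{OVV} D. Orlov, A. Vishik, V. Voevodsky, \textit{An exact sequence for $K^M_*/2$ with applications to quadratic forms}, Ann. of Math. 165 (2007).

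\bibitem{SV} A. Smirnov, A. Vishik, \textit{Subtle characteristic classes}, arXiv:1401.6661.

\bibitem{T} F. Tanania, \textit{Subtle characteristic classes and Hermitian forms}, Doc. Math. 24 (2019).

\bibitem{V1} V. Voevodsky, \textit{Reduced power operations in motivic cohomology}, Publ. Math. Inst. Hautes \'Etudes Sci. 98 (2003), 1--57.

\bibitem{V2} V. Voevodsky, \textit{Motivic cohomology with $\mathbb{Z}/2$-coefficients}, Publ. Math. Inst. Hautes \'Etudes Sci. 98 (2003), 59--104.

\end{thebibliography}
}

\end{document}
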